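\documentclass{amsart}

\usepackage{enumerate,fullpage,amssymb}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Norm}[1]{\left\Vert #1 \right\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Zeros of Hurwitz zeta functions near the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha \in (0,1)$ be irrational and not a Liouville number, and let $\zeta(s,\alpha)$ be the Hurwitz zeta function. We determine the distribution of its values and zeros at height $T$ and distance $x$ from the critical line, throughout the range $1/\log T = o(x)$, $x = o(1)$. After rescaling, $\zeta(s,\alpha)$ converges in distribution to a Gaussian analytic function, and its zeros converge to the determinantal process of the Bergman kernel. On each side of the critical line, the number of zeros with ordinate in $(T,2T]$ and distance greater than $x$ from the line is asymptotic to $T/(4\pi x)$, and almost all of these zeros are simple. The results are unconditional, and they apply to every algebraic irrational $\alpha$.
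\end{abstract}

\maketitle

The subject of this paper is the Hurwitz zeta function
\[ \zeta(s,\alpha) = \sum_{n=0}^\infty (n+\alpha)^{-s} \]
with a fixed irrational shift $\alpha \in (0,1)$. Two questions about its behavior at a large height $T$ will occupy us:
\begin{center}
(1) How are its values distributed at a small distance $x$ from the critical line?
\end{center}
and
\begin{center}
(2) How many of its zeros lie farther than $x$ from the critical line, and how are they arranged?
\end{center}
Littlewood's lemma links the two, since it expresses the number of zeros through the mean of $\log|\zeta(s,\alpha)|$. An answer to the first question therefore leads to an answer to the second, provided one can control the rare occasions when $\zeta(s,\alpha)$ is extremely small.

For rational $\alpha$, both questions are governed by the Euler products of Dirichlet $L$-functions. For irrational $\alpha$ there is no such structure, and Heap and Sahay \cite{HS} have predicted Gaussian behavior on the critical line. A particular shift presents a difficulty that a random model does not. The frequencies $\log(n+\alpha)$ may satisfy linear relations, exactly if $\alpha$ is algebraic and approximately if it is close to an algebraic number. This is why algebraic irrational shifts have long been the hardest case of the theory \cite{C,Go,M2}.

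We answer both questions for every irrational $\alpha$ that is not a Liouville number, whenever
\[ x \to 0 \quad \text{and} \quad x \log T \to \infty, \]
however slowly. For $t$ chosen uniformly from $[T,2T]$, the quantity $\sqrt{2x}\, \zeta(\frac12 + x + it,\alpha)$ tends in distribution to a standard complex Gaussian. The zeros $\beta + i\gamma$ satisfy
\[ \#\{ \beta > \tfrac12 + x,\ T < \gamma \leq 2T \} \sim \#\{ \beta < \tfrac12 - x,\ T < \gamma \leq 2T \} \sim \frac{T}{4\pi x}, \]
and their local statistics at scale $x$ are determinantal. The hypothesis on $\alpha$ covers all algebraic irrationals and the fractional parts of $e$ and $\pi$. It excludes only a set of Hausdorff dimension zero.

Our method stops just short of the critical line. It needs $x \log T \to \infty$, and we do not prove the conjectures of \cite{HS}, which concern $x = 0$.

\medskip

The paper has two parts. The first, Sections \ref{sec:series}--\ref{sec:limit}, treats question (1). Section \ref{sec:series} attaches a Dirichlet series to each side of the critical line. All of the arithmetic is in Section \ref{sec:moments}, where Theorem \ref{thm:moments} shows that short pieces of these series have Gaussian moments, with a power saving. The limit theorem and the local statistics of the zeros follow in Section \ref{sec:limit}.

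The second part, Sections \ref{sec:small} and \ref{sec:count}, completes the answer to question (2). In Section \ref{sec:small} we bound the logarithm of the zeta function in mean square. The bound loses no power of $\log T$ or $\log\log T$, and this is what allows $x \log T$ to grow arbitrarily slowly. Our main result, the zero count, is Theorem \ref{thm:count}.

\medskip

\section{A Dirichlet series for each side of the line} \label{sec:series}

We write $s = \sigma + it$ and $e(u) = e^{2\pi i u}$, and we let $\Norm{u}$ be the distance from $u$ to the nearest integer. Throughout, $\alpha \in (0,1)$ is fixed, and we assume that for some $\mu \geq 1$,
\begin{equation} \label{eq:dio}
\Norm{q\alpha} \gg q^{-\mu} \qquad (q = 1,2,\dotsc).
\end{equation}
This says exactly that $\alpha$ is neither rational nor a Liouville number. Implied constants may depend on $\alpha$ and on any parameter described as fixed, and $T$ is sufficiently large in terms of these. The symbols $\E$ and $\PP$ refer to a uniformly distributed $t \in [T,2T]$, or to the Gaussian variables introduced below.

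\begin{defn}
A positive function $x = x(T)$ is \emph{admissible} if $x \to 0$ and $x \log T \to \infty$ as $T \to \infty$.
\end{defn}

Let $F(s,\alpha)$ be the analytic continuation of $\sum_{n \geq 1} e(n\alpha) n^{-s}$. We define
\begin{equation} \label{eq:Z}
Z_+(s) = \zeta(s,\alpha), \qquad Z_-(s) = \frac{(2\pi)^s e^{\pi i s/2}}{\Gamma(s)}\, \zeta(1-s,\alpha) = F(s,\alpha) + e^{\pi i s} F(s,-\alpha),
\end{equation}
where the last equality is Hurwitz's functional equation. Since $\zeta(\overline{s},\alpha) = \overline{\zeta(s,\alpha)}$, a point $\beta + i\gamma$ with $\gamma > 0$ is a zero of $\zeta(s,\alpha)$ if and only if $1 - \beta + i\gamma$ is a zero of $Z_-$, and the multiplicities agree. It therefore suffices to study $Z_+$ and $Z_-$ to the right of the critical line.

The letter $Z$ will stand for either function. We put
\[ (c_n,\nu_n) = \begin{cases} (1,\, n+\alpha) \text{ for } n \geq 0, & \text{if } Z = Z_+ \\ (e(n\alpha),\, n) \text{ for } n \geq 1, & \text{if } Z = Z_-. \end{cases} \]
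We need a few standard facts, for which the reader may consult \cite[Chapters 2 and 3]{LG}. The functions $\zeta(s,\alpha)$ and $F(s,\pm\alpha)$ grow at most polynomially in vertical strips, so the last term of \eqref{eq:Z} is exponentially small in $t$. There is a constant $C$ such that
\begin{equation} \label{eq:approx}
Z(s) = \sum_{n \leq CT} c_n \nu_n^{-s} + O(T^{-1/2}) \qquad (\tfrac12 \leq \sigma \ll 1,\ T/2 \leq t \leq 3T).
\end{equation}
Finally, let $Z^0$ be $Z$ divided by the first term of its series. That term has modulus at least $1$ for $\sigma > 0$, and we may fix $\sigma_0 \geq 2$ so that
\begin{equation} \label{eq:far}
|Z^0(s) - 1| \leq \tfrac12 \qquad (\sigma \geq \sigma_0,\ t \geq T/2).
\end{equation}

The numbers $\log \nu_n$ with $n \leq CT$ are $\gg 1/T$ apart. Hence the Montgomery--Vaughan mean value theorem \cite{MV} gives
\begin{equation} \label{eq:MV}
\E \Big| \sum_{n \leq CT} a_n \nu_n^{-it} \Big|^2 \ll \sum_{n \leq CT} |a_n|^2 \qquad (a_n \in \C).
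\end{equation}

Given an admissible $x$, our basic object is the random function
\[ f_t(z) = \sqrt{x}\, Z(\tfrac12 + it + xz) \qquad (z \in \HH), \]
where $\HH = \{ z : \Re z > 0\}$. For large $T$, it is holomorphic in any region $|z| \ll 1/x$. With the abbreviation $u_n = x \log \nu_n$, formula \eqref{eq:approx} reads
\begin{equation} \label{eq:ft}
f_t(z) = \sqrt{x} \sum_{n \leq CT} e^{-z u_n} c_n \nu_n^{-1/2-it} + O(T^{-1/2}) \qquad (z \in \HH,\ |z| \ll 1/x).
\end{equation}
Combining this with \eqref{eq:MV}, we obtain
\begin{equation} \label{eq:L2}
\E |f_t(z)|^2 \ll 1 \qquad (\Re z \gg 1,\ |z| \ll 1/x).
\end{equation}

\medskip

\section{Gaussian moments for short Dirichlet polynomials} \label{sec:moments}

In this section we compare the functions $c_n \nu_n^{-it}$ with independent standard complex Gaussians $\xi_n$, normalized so that $\E|\xi_n|^2 = 1$.

\begin{defn}
Let $M \geq 30$ and $B > 1$. An \emph{$(M,B)$-block} is a sum
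\[ D(t) = \sum_{M \leq n \leq M^B} w(n) c_n \nu_n^{-1/2-it}, \]
where the supremum of $|w|$ plus the total variation of $w$ is at most $\log M$. Its \emph{model} is the Gaussian variable $D^* = \sum w(n) \nu_n^{-1/2} \xi_n$.
\end{defn}

\begin{theorem} \label{thm:moments}
Fix an integer $k \geq 1$ and a number $B > 1$. There is an $\eta > 0$ with the following property. If $30 \leq M \leq T^\eta$ and $0 \leq r,l \leq k$, then any $(M,B)$-blocks $D_1,\dotsc,D_r,E_1,\dotsc,E_l$ satisfy
\[ \E\big[ D_1 \dotsm D_r\, \overline{E_1 \dotsm E_l} \big] = \E\big[ D_1^* \dotsm D_r^*\, \overline{E_1^* \dotsm E_l^*} \big] + O(M^{-\eta}). \]
\end{theorem}

Each case of the theorem has predecessors. For algebraic $\alpha$, Bourgain, Garaev, Konyagin, and Shparlinski \cite{BGKS} and Heap, Sahay, and Wooley \cite{HSW} showed that the equation $\prod (m_i+\alpha) = \prod (n_j + \alpha)$ has few nontrivial solutions in a cube. The divisibility argument in Lemma \ref{lem:paucity} comes from \cite{HSW}. We apply it at the smallest variable, which accommodates harmonic weights, and we make it uniform in the minimal polynomial, which accommodates transcendental shifts. The case of $Z_-$ is related to the work of Benatar, Nishry, and Rodgers \cite{BNR}, Soundararajan and Xu \cite{SX}, and Wang \cite{W} on additive twists of random multiplicative functions. The matrix parametrization in Lemma \ref{lem:twist} is a familiar device, going back at least to Vaughan and Wooley \cite{VW}.

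For the rest of the section, $k$ and $B$ are fixed, and $\epsilon > 0$ is arbitrarily small and may change from line to line. We use the divisor bound freely. A \emph{tuple} is a list of integers $(m_1,\dotsc,m_r;n_1,\dotsc,n_l)$ in $[M,M^B]$. Its \emph{weight} is $(\prod m_i \prod n_j)^{-1/2}$, and it is \emph{diagonal} if the $n_j$ are a rearrangement of the $m_i$. The height of a polynomial is the largest absolute value of a coefficient.

Our first lemma says that, at a given height $T$, all approximate relations come from a single algebraic number.

\begin{lemma} \label{lem:resultant}
There is a constant $c > 0$ such that the following holds for $1 \leq H \leq T^c$. If there are nonzero $P \in \Z[X]$ of degree at most $k$ and height at most $H$ with $|P(\alpha)| \leq T^{-1/2}$, then they are all divisible by one primitive irreducible $g \in \Z[X]$. It has degree between $2$ and $k$, and height $O(H)$.
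\end{lemma}

\begin{proof}
Such a $P$ is not constant. It is an integer times a product of at most $k$ primitive irreducible polynomials, each of height $O(H)$ by Gelfond's inequality. One of these factors, say $g$, has $|g(\alpha)| \leq T^{-1/(2k)}$. A linear $g$ would have $|g(\alpha)| \gg H^{-\mu}$ by \eqref{eq:dio}, so $\deg g \geq 2$ when $c$ is small.

Suppose two polynomials $P$ produce factors $g_1 \neq \pm g_2$. Their resultant is a nonzero integer of the form $A_1 g_1 + A_2 g_2$, where $A_1,A_2 \in \Z[X]$ have degree less than $k$ and height $O(H^{2k})$. Evaluating at $\alpha$ gives $1 \ll H^{2k} T^{-1/(2k)}$, which is false when $c$ is small.
\end{proof}

\begin{lemma} \label{lem:paucity}
Let $1 \leq r,l \leq k$, and let $g \in \Z[X]$ be primitive and irreducible, with degree between $2$ and $k$ and height $O(M^{kB})$. Consider the tuples such that
\begin{enumerate}[(i)]
\item $m_i \neq n_j$ for all $i$ and $j$,
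\item $\prod m_i \asymp \prod n_j$, and
\item $g$ divides $P(X) = \prod (X+m_i) - \prod (X+n_j)$.
\end{enumerate}
Their total weight is $O(M^{\epsilon - 1/3})$, uniformly in $g$.
\end{lemma}

\begin{proof}
Let $a$ be the leading coefficient of $g$. Multiplying the identities $\prod(\theta + m_i) = \prod(\theta+n_j)$ over the roots $\theta$ of $g$, we find that
\[ |a|^l \prod_i |g(-m_i)| = |a|^r \prod_j |g(-n_j)|. \]
This is a nonzero integer of size $M^{O(1)}$, and $g$ takes each value at most $k$ times. Thus either half of a tuple determines the other, up to $O(M^\epsilon)$ choices.

By symmetry, we may assume that the smallest entry is $n_1 = y$. Fix $y$, along with one of the $O(\log M)$ dyadic ranges $U \leq \prod m_i < 2U$. Each remaining tuple has weight $\asymp 1/U$. We count them in two ways. First, $n_2 \dotsm n_l \ll U/y$, so there are $O(M^\epsilon U/y)$ tuples. Second,
\[ P(-y) = \prod_i (m_i - y) \]
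is a positive integer less than $2U$, and it is divisible by $g(-y)$, by Gauss's lemma. Its value determines the $m_i$ up to $O(M^\epsilon)$ choices, so there are $O(M^\epsilon U/|g(-y)|)$ tuples. The total weight is therefore
\[ \ll M^\epsilon \sum_{y \geq M} \frac{1}{\max(y, |g(-y)|)}. \]
In a range $Y \leq y < 2Y$, there are $O(Y^{2/3})$ integers for which $-y$ lies within $Y^{2/3}$ of a root of $g$. All the others have $|g(-y)| \geq Y^{4/3}$. Hence this range contributes $O(Y^{-1/3})$ to the sum, and the lemma follows.
\end{proof}

For $Z_-$, nondiagonal solutions are plentiful. We must show that they cancel.

\begin{lemma} \label{lem:twist}
Let $1 \leq r,l \leq k$, and let $w_i, w_j'$ be coefficient functions of $(M,B)$-blocks. With $G = M^{1/(2k^2)}$,
\[ \sum \frac{\prod_i w_i(m_i) \prod_j \overline{w_j'(n_j)}}{\prod_i m_i}\, e\Big( \alpha \sum_i m_i - \alpha \sum_j n_j \Big) \ll M^\epsilon G^{-1/(6\mu)}, \]
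where the outer sum is over the nondiagonal tuples with $\prod m_i = \prod n_j$.
\end{lemma}

\begin{proof}
Every solution of $\prod m_i = \prod n_j$ has a unique representation
\[ m_i = \prod_j q_{i,j}, \qquad n_j = \prod_i q_{i,j}, \]
in which the $q_{i,j}$ are positive integers with $\gcd(q_{i,j},q_{i',j'}) = 1$ whenever $i < i'$ and $j > j'$. Indeed, the exponents of each prime are forced, one after another, starting from the upper left corner of the matrix.

Call the position $(i,j)$ \emph{active} if $q_{i,j} \geq G$ and $m_i \neq n_j$. We claim that a tuple with no active position is diagonal. To see this, join row $i$ to column $j$ when $q_{i,j} \geq G$. On a connected component of the resulting graph, all the $m_i$ and $n_j$ share one value $v \geq M$. If the component has $r'$ rows and $l'$ columns, then $v^{r'-l'}$ is a ratio of products of entries smaller than $G$. It thus lies between $M^{-1/2}$ and $M^{1/2}$, so $r' = l'$. This proves the claim.

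Sort the nondiagonal tuples by their lexicographically first active position $(i,j)$. Fix that position and every entry except $q = q_{i,j}$. Let $R$ be the product of the fixed entries, and write $m_i = qa$ and $n_j = qb$, where $a \neq b$. There are $O(1)$ values of $q \geq G$ for which $qa$ or $qb$ equals one of the other coordinates of the tuple. Including or omitting these costs $O(M^\epsilon/(GR))$. For all other $q$, the tuple is nondiagonal, and the activity of the other positions does not depend on $q$. Up to the stated cost, the sum over $q$ is therefore either empty, or of the form
\begin{equation} \label{eq:inner}
\frac{1}{R} \sum_{q \in I,\ \gcd(q,Q) = 1} \frac{W(q)}{q}\, e(\alpha q (a-b)).
\end{equation}
Here $I$ is a subinterval of $[G,M^B]$, $Q$ divides $R$, and $W$ has supremum and total variation $O(M^\epsilon)$. Note that the sum of $1/R$ over all choices of the fixed entries is $O(M^\epsilon)$.

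Let $D = G^{1/(6\mu)}$ and $h = |a-b|$. First suppose that $\Norm{\alpha d h} > G^{-1/2}$ for every positive integer $d \leq D$. We remove the coprimality condition in \eqref{eq:inner} by M\"obius inversion over $d \mid Q$. Each $d > D$ contributes $O(M^\epsilon/(DR))$, trivially. Each $d \leq D$ contributes
\[ \ll \frac{M^\epsilon}{R\, G \Norm{\alpha d h}} \leq \frac{M^\epsilon}{R\, G^{1/2}}, \]
by partial summation against a geometric series. Altogether, these choices of the fixed entries contribute $O(M^\epsilon/D)$.

For the remaining choices, we bound \eqref{eq:inner} by $O(M^\epsilon/R)$. Given $d \leq D$, condition \eqref{eq:dio} shows that the integers $h$ with $\Norm{\alpha d h} \leq G^{-1/2}$, one of which is zero, are spaced $\gg G^{1/(2\mu)}/D = D^2$ apart. So the sum of $1/h$ over all positive $h \leq M^B$ that arise is $O(M^\epsilon/D)$. Now $a$ and $b$ are products of disjoint sets of entries, and $ab \geq h \min(a,b)$. Consequently, the sum of $1/R$ over the remaining choices is
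\[ \ll M^\epsilon \sum_{a,b} \frac{1}{h \min(a,b)} \ll \frac{M^\epsilon}{D}. \qedhere \]
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Expand both sides as sums over tuples. A diagonal tuple with distinct $m_i$ contributes equally to the two sides. The diagonal tuples with a repetition among the $m_i$ contribute $O(M^{\epsilon-1})$ to each. Nondiagonal tuples contribute nothing on the right, so it remains to bound their contribution on the left.

Put $A = \prod \nu_{m_i}$ and $A' = \prod \nu_{n_j}$. If $|A - A'| > T^{-1/2}$, then
\[ \E\, (A'/A)^{it} \ll \frac{1}{T |\log(A'/A)|} \ll M^{kB} T^{-1/2}. \]
There are at most $M^{2kB}$ tuples, so these terms total $O(M^{-1})$ when $\eta$ is small.

We are left with the nondiagonal tuples for which $|A-A'| \leq T^{-1/2}$. When $Z = Z_-$, this means that $A = A'$, and Lemma \ref{lem:twist} applies. When $Z = Z_+$, cancel pairs of equal entries $m_i = n_j$ until none remain. Summing over the cancelled entries costs a factor $O(M^\epsilon)$. The reduced tuple gives a nonzero polynomial $P = \prod(X+m_i) - \prod(X+n_j)$ of height at most $(2M^B)^k$, and $|P(\alpha)| \leq T^{-1/2}$. This inequality forces both products to be nonempty, with $\prod m_i \asymp \prod n_j$. By Lemma \ref{lem:resultant}, all these polynomials have a common irreducible factor of degree at least $2$. Lemma \ref{lem:paucity} now bounds the contribution by $O(M^{\epsilon - 1/3})$.
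\end{proof}

Heap and Sahay derive their moment conjecture from the sum in the next corollary. They point out in \cite[\S 1]{HS} that the effect of nondiagonal solutions on this sum is unclear when $\alpha$ is algebraic of degree less than $k$. We can now see that they do not change the main term.

\begin{cor}
For each fixed $k \geq 1$,
\[ \sum_{\substack{0 \leq m_i, n_i \leq N \\ \prod_{i=1}^k (m_i+\alpha) = \prod_{i=1}^k (n_i+\alpha)}} \ \prod_{i=1}^k \frac{1}{m_i+\alpha} \sim k!\, (\log N)^k \qquad (N \to \infty). \]
\end{cor}

\begin{proof}
Give exponential polynomials the norm $\Norm{S}_{2k} = \lim_{T \to \infty} (\E|S|^{2k})^{1/(2k)}$. The left side is $\Norm{S}_{2k}^{2k}$, where $S = \sum_{n \leq N} (n+\alpha)^{-1/2-it}$. Fix $\delta \in (0,1)$. By Theorem \ref{thm:moments}, the part of $S$ with $n \geq N^\delta$ has norm asymptotic to $(k!)^{1/(2k)} ((1-\delta)\log N)^{1/2}$. Likewise, a part with $M \leq n < M^2$ has norm $O(\sqrt{\log M})$. By the triangle inequality, the part with $n < N^\delta$ has norm $O(1 + \sqrt{\delta \log N})$, with a constant independent of $\delta$. Now let $\delta \to 0$.
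\end{proof}

\medskip

\section{The Gaussian limit} \label{sec:limit}

Define a random holomorphic function on $\HH$ by
\[ \mathcal{G}(z) = \frac{\sqrt{2}}{z+1} \sum_{n=0}^\infty \xi_n \Big( \frac{z-1}{z+1} \Big)^n. \]
It is a centered complex Gaussian process, with covariance
\[ \E\big[ \mathcal{G}(z) \overline{\mathcal{G}(z')} \big] = \frac{1}{z + \overline{z'}} = \int_0^\infty e^{-(z+\overline{z'})u}\, du \qquad (z,z' \in \HH). \]

\begin{theorem} \label{thm:limit}
Let $x$ be admissible, and let $Z$ be either $Z_+$ or $Z_-$. Then $f_t$ converges in distribution to $\mathcal{G}$, in the uniform topology on each compact subset of $\HH$. In particular,
\[ \sqrt{2x}\, \zeta(\tfrac12 + x + it,\alpha) \]
converges in distribution to a standard complex Gaussian.
\end{theorem}

On a fixed line $\sigma > \frac12$, the Hurwitz zeta function has a limiting distribution that depends on the arithmetic of $\alpha$. See \cite{LG} for rational and transcendental shifts, and Mine \cite{M1} for algebraic ones. Theorem \ref{thm:limit} says that, under \eqref{eq:dio}, this dependence disappears as we approach the critical line. For Dirichlet series with independent random coefficients, limit theorems of this type were obtained by Buraczewski, Dong, Iksanov, and Marynych \cite{BDIM}.

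\begin{proof}
Fix $\delta \in (0,1)$, and put $M = e^{\delta/x}$ and $B = \delta^{-2}$. Since $x$ is admissible, $M \to \infty$ and $M = T^{o(1)}$. For each fixed $z \in \HH$, the sum
\[ D_z(t) = \sqrt{x} \sum_{M \leq n \leq M^B} e^{-z u_n} c_n \nu_n^{-1/2-it} \]
is eventually an $(M,B)$-block. Comparing a sum with an integral, we have
\[ \E\big[ D_z^* \overline{D_{z'}^*} \big] \to \int_\delta^{1/\delta} e^{-(z+\overline{z'})u}\, du. \]
By Theorem \ref{thm:moments} and the method of moments, any finite collection of the $D_z$ converges jointly to the complex Gaussian vector with these covariances. On the other hand, \eqref{eq:ft} and \eqref{eq:MV} give
\[ \limsup_{T \to \infty} \E |f_t(z) - D_z(t)|^2 \ll \delta + \int_{1/\delta}^\infty e^{-2u \Re z}\, du, \]
with a constant independent of $\delta$. Letting $\delta \to 0$, we see that the finite-dimensional distributions of $f_t$ converge to those of $\mathcal{G}$.

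By \eqref{eq:L2} and the subharmonicity of $|f_t|^2$, the maximum of $|f_t|^2$ on any fixed compact subset of $\HH$ has bounded expectation. Tightness follows from Montel's theorem.
\end{proof}

Peres and Vir\'ag \cite{PV} proved that the zeros of $\sum \xi_n w^n$ in the unit disc are almost surely simple, and form the determinantal process of the Bergman kernel. By conformal invariance of that kernel, the zeros of $\mathcal{G}$ have correlation functions
\begin{equation} \label{eq:det}
\det\left( \frac{1}{\pi (z_i + \overline{z_j})^2} \right)_{i,j=1}^n \qquad (z_1,\dotsc,z_n \in \HH).
\end{equation}
The zeros of a nonzero holomorphic function depend continuously on the function, so we obtain the following.

\begin{cor} \label{cor:det}
Let $x$ be admissible. Let $\beta + i\gamma$ run through the zeros of $\zeta(s,\alpha)$ strictly to the right of the critical line, or else through those strictly to the left. In either case, the points
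\[ \frac{|\beta - \frac12| + i(\gamma - t)}{x} \]
converge in distribution, in the vague topology on $\HH$, to the determinantal process \eqref{eq:det}.
\end{cor}

\medskip

\section{Small values} \label{sec:small}

Corollary \ref{cor:det} gives a lower bound for the number of zeros, but no upper bound. A small set of heights $t$ could still carry most of them. The next proposition will rule this out. Throughout the section, $x$ is admissible.

\begin{prop} \label{prop:log}
We have $\E (\log|f_t(1)|)^2 \ll 1$. Consequently, if $\gamma_0$ is Euler's constant, then
\begin{equation} \label{eq:meanlog}
\frac{1}{T} \int_T^{2T} \log|Z(\tfrac12 + x + it)|\, dt = \frac12 \log \frac{1}{2x} - \frac{\gamma_0}{2} + o(1).
\end{equation}
\end{prop}

The usual way to bound such a logarithm, as in \cite{LL}, is to apply Jensen's formula from a point in the half-plane of absolute convergence. In our coordinates that point is at distance about $1/x$, and a power of this distance is lost. We will show that $f_t$ is almost always reasonably large at a much closer point.

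The first lemma records the cost of the distance. For $K \geq 1$, let
\[ R_K = \{ z : \tfrac12 \leq \Re z \leq 4K,\ |\Im z| \leq 4K \}, \qquad R_K' = \{ z : 1 \leq \Re z \leq K,\ |\Im z| \leq 2K \}. \]

\begin{lemma} \label{lem:chain}
There is an absolute constant $C_0$ with the following property. If $f$ is holomorphic near $R_K$ and $|f| \leq A$ on $R_K$, then
\[ \left( \int_{-1}^1 \log^2 \frac{A}{|f(1+iy)|}\, dy \right)^{1/2} \ll K^{C_0} \log \frac{A}{|f(z_0)|} \qquad (z_0 \in R_K',\ f(z_0) \neq 0). \]
\end{lemma}

\begin{proof}
The function $v = \log(A/|f|)$ is nonnegative and superharmonic on $R_K$. For $z \in R_K'$, let $\Delta_z$ be the closed disc of radius $\Re z/100$ about $z$, and let $\ell(z)$ be the minimum of $v$ on $\Delta_z$, attained at $w_z$. If $z' \in R_K' \cap \Delta_z$, then the disc of radius $\Re z/25$ about $w_z$ contains $\Delta_{z'}$ and lies in $R_K$. The mean of $v$ on this larger disc is at most $\ell(z)$. Comparing areas gives $\ell(z') \leq 17\, \ell(z)$. Any two points of $R_K'$ can be joined by $O(\log 2K)$ such steps, by traveling along horizontal lines and the line $\Re z = K$. Hence
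\[ \ell(z) \ll K^{C_0} v(z_0) \qquad (z \in R_K'). \]

Now let $z = 1+iy$ with $|y| \leq 1$. We apply Jensen's formula and the Borel--Carath\'eodory theorem in the disc of radius $1/3$ about $w_z$, as in \cite[\S 3.9]{T}. They show that $f$ has $O(\ell(z))$ zeros $\rho$ within $1/6$ of $w_z$, and that
\[ v(w) = -\sum_\rho \log|w - \rho| + O(\ell(z)) \qquad (w \in \Delta_z). \]
So the $L^2$ norm of $v$ on the vertical diameter of $\Delta_z$ is $O(\ell(z))$. A bounded number of these diameters cover the segment of integration.
\end{proof}

Let $K_*$ be the least power of $2$ with $x K_* \geq \sigma_0$. By \eqref{eq:far},
\begin{equation} \label{eq:Kstar}
|f_t(K_*)| \geq \tfrac12 \sqrt{x} \gg K_*^{-1/2} \qquad (T \leq t \leq 2T).
\end{equation}
To find a closer point, we isolate one block of $f_t$ by convolution in the vertical direction. The high moments of that block are available, although those of $f_t$ are not.

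\begin{lemma} \label{lem:near}
There is a constant $a > 0$ such that, for every fixed integer $p \geq 1$,
\[ \PP\Big( \max_{|y| \leq 2K} |f_t(1+iy)| < a \Big) \ll K^{-p} \qquad (K = 1,2,\dotsc,K_*). \]
\end{lemma}

\begin{proof}
Fix a nonzero, smooth, real function $\phi$ supported in $[2,3]$, and write $\phi(u) = \int \kappa(y) e^{-iuy}\, dy$ with $\kappa$ a Schwartz function. Put $M = e^{1/x}$. For $j = 1,\dotsc,K$, define
\[ D_j = \sqrt{x} \sum_n \phi(u_n) e^{-(1+ij)u_n} c_n \nu_n^{-1/2-it}, \qquad I_j = \int_{-K}^K f_t(1+ij+iy) \kappa(y)\, dy. \]
The coefficient function of $D_j$ has supremum and variation $O(\sqrt{x} K) = O(x^{-1/2})$. Thus $D_j$ is an $(M,3)$-block. Uniformly in $u$, we have
\[ \int_{-K}^K \kappa(y) e^{-iuy}\, dy = \phi(u) + O(K^{-p}). \]
Since $K \ll \log T$, it follows from \eqref{eq:ft} and \eqref{eq:MV} that
\begin{equation} \label{eq:IjDj}
\E |I_j - D_j|^2 \ll K^{-2p} + T^{-1} \ll K^{-p-1}.
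\end{equation}

We next show that $V = K^{-1} \sum_j |D_j|^2$ is concentrated. Let $V^* = K^{-1} \sum_j |D_j^*|^2$. Comparison with an integral, followed by integration by parts, gives
\[ \E\big[ D_j^* \overline{D_{j'}^*} \big] = \int \phi(u)^2 e^{-2u - i(j-j')u}\, du + O(M^{-1}) \ll \frac{1}{1 + |j-j'|}. \]
In particular, $v = \E V^*$ tends to $v_0 = \int \phi(u)^2 e^{-2u}\, du > 0$. By diagonalizing the covariance matrix, we see that $V^* - v$ is distributed like $\sum_n \lambda_n (|\xi_n|^2 - 1)$, where
\[ \sum_n \lambda_n^2 = K^{-2} \sum_{j,j'} \big| \E\big[ D_j^* \overline{D_{j'}^*} \big] \big|^2 \ll K^{-1}. \]
The Marcinkiewicz--Zygmund inequality yields $\E (V^* - v)^{2p} \ll K^{-p}$. Now $(V-v)^{2p}$ is a linear combination of products of the $D_j$ and their conjugates, and the absolute values of its coefficients have bounded sum. Since $M = T^{o(1)}$ and $K \ll \log M$, Theorem \ref{thm:moments} shows that
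\begin{equation} \label{eq:V}
\E (V-v)^{2p} \ll K^{-p} + M^{-\eta} \ll K^{-p}.
\end{equation}

Choose $a$ so that $a \int |\kappa| = \sqrt{v_0}/4$. On the event in the statement, every $|I_j|$ is at most $\sqrt{v_0}/4$. Then either $|I_j - D_j| > \sqrt{v_0}/4$ for some $j$, or else $V \leq v_0/4$. By \eqref{eq:IjDj}, \eqref{eq:V}, and Markov's inequality, each alternative has probability $O(K^{-p})$.
\end{proof}

\medskip

\begin{proof}[Proof of Proposition \ref{prop:log}]
Let $K(t)$ be the least power of two $K \leq K_*$ for which $\max_{|y| \leq 2K} |f_t(1+iy)| \geq a$. If there is none, let $K(t) = K_*$. By Lemma \ref{lem:near},
\[ \PP( K(t) = K ) \ll K^{-p}. \]
When $K(t) = K$, there is a point $z_0 \in R_K'$ with $|f_t(z_0)| \gg K^{-1/2}$, by definition or by \eqref{eq:Kstar}. Put $A_K = 2 + \max_{R_K} |f_t|$. Then Lemma \ref{lem:chain} gives
\[ \int_{-1}^1 (\log|f_t(1+iy)|)^2\, dy \ll K^{2C_0} \log^2(K A_K) \qquad (K(t) = K). \]
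Subharmonicity on discs of radius $1/4$ and \eqref{eq:L2} show that $\E A_K^2 \ll K^2$. In particular, $\E \log^4(K A_K) \ll K^2$. We fix $p > 4C_0 + 2$ and use Cauchy--Schwarz to obtain
\[ \E \int_{-1}^1 (\log|f_t(1+iy)|)^2\, dy \ll \sum_{K = 1,2,4,\dotsc} K^{2C_0} \cdot K \cdot K^{-p/2} \ll 1. \]
Since $f_t(1+iy) = f_{t+xy}(1)$, the left side is at least $\E(\log|f_t(1)|)^2$. This proves the first assertion.

The variables $\log|f_t(1)|$ are therefore uniformly integrable. By Theorem \ref{thm:limit}, their means tend to $\E \log|\mathcal{G}(1)|$. As $|\mathcal{G}(1)|^2$ is exponentially distributed with mean $1/2$, this limit equals $-(\log 2 + \gamma_0)/2$. That is \eqref{eq:meanlog}.
\end{proof}

\medskip

\section{Counting zeros} \label{sec:count}

Let $N_+(x,T)$ be the number of zeros $\beta + i\gamma$ of $\zeta(s,\alpha)$ with $\beta > \frac12 + x$ and $T < \gamma \leq 2T$, counted with multiplicity. Define $N_-(x,T)$ in the same way, with the condition $\beta < \frac12 - x$.

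\begin{theorem} \label{thm:count}
Let $\alpha \in (0,1)$ be irrational and not a Liouville number. If $x \to 0$ and $x \log T \to \infty$, then
\[ N_+(x,T) \sim N_-(x,T) \sim \frac{T}{4\pi x}. \]
Moreover, all but $o(T/x)$ of these zeros are simple.
\end{theorem}

The study of zeros off the critical line began with Davenport and Heilbronn \cite{DH}, who found zeros with $\beta > 1$ for transcendental $\alpha$ and for rational $\alpha \neq \frac12, 1$. Cassels \cite{C} added the algebraic irrationals. Inside the critical strip, attention has centered on fixed substrips of $\frac12 < \sigma < 1$. We refer to Gonek \cite{Go} and Mine \cite{M0} for results there, and to Mine \cite{M2} for the algebraic case.

The closest analogue of Theorem \ref{thm:count} that we know is due to Lamzouri and Lee \cite{LL}. They give an asymptotic formula for linear combinations of $L$-functions, the class to which rational shifts belong, when $1/x$ lies between $\log\log T$ and a small power of $\log T$. Their count has order $T/(x \sqrt{\log(1/x)})$, which is smaller than ours.

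\begin{proof}
Let $Z = Z_\pm$, and abbreviate $N(u) = N_\pm(u,T)$. As explained in Section \ref{sec:series}, $N(u)$ counts the zeros of $Z$ with real part greater than $\frac12 + u$ and ordinate in $(T,2T]$. We apply Littlewood's lemma \cite[\S 9.9]{T} to $Z^0$. By \eqref{eq:far} and polynomial growth, the argument of $Z^0$ is $O(\log T)$ on the horizontal sides of the rectangle \cite[\S 9.4]{T}. Thus, uniformly for $0 < u < 1$,
\[ 2\pi \int_u^\infty N(u')\, du' = \int_T^{2T} \log|Z^0(\tfrac12 + u + it)|\, dt - \int_T^{2T} \log|Z^0(\sigma_0 + it)|\, dt + O(\log T). \]

Fix $b > 1$, and subtract this identity at $u = bx$ from the one at $u = x$. The function $\log|Z^0| - \log|Z|$ is a constant multiple of $\sigma$, so we may replace $Z^0$ by $Z$ at a cost of $O(xT)$. Both $x$ and $bx$ are admissible, so \eqref{eq:meanlog} gives
\[ \int_x^{bx} N(u)\, du = \frac{T \log b}{4\pi} + o(T). \]
The same formula holds for the integral from $x/b$ to $x$. Since $N$ is nonincreasing,
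\[ \frac{\log b}{b-1} + o(1) \leq \frac{4\pi x N(x)}{T} \leq \frac{\log b}{1 - 1/b} + o(1). \]
Letting $b \to 1$ proves the asymptotic formula.

For the last assertion, fix $R > 1$, and let $S(t)$ be the number of simple zeros of $f_t$ in the rectangle $1 < \Re z < R$, $0 < \Im z < 1$. By \eqref{eq:det}, the zeros of $\mathcal{G}$ have intensity $1/(4\pi (\Re z)^2)$. They are almost surely simple, so Theorem \ref{thm:limit}, Rouch\'e's theorem, and Fatou's lemma give
\[ \liminf_{T \to \infty} \E\, S(t) \geq \frac{1}{4\pi} \Big( 1 - \frac1R \Big). \]
A given zero of $Z$ is counted by $S(t)$ for a set of $t$ of measure at most $x$. Apart from $O(\log T)$ zeros with ordinate in $(2T,2T+1]$, every zero that occurs is among those counted by $N(x)$. Hence at least
\[ \Big( 1 - \frac1R - o(1) \Big) \frac{T}{4\pi x} \]
of the latter are simple. Now let $R \to \infty$.
\end{proof}

The total number of zeros with $T < \gamma \leq 2T$ is asymptotic to $(T/2\pi) \log T$, by a theorem of Spira \cite{S}. This lets us state the result as a proportion.

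\begin{cor}
If $\psi \to \infty$ and $\psi = o(\log T)$, then the proportion of zeros with $T < \gamma \leq 2T$ that lie farther than $\psi/\log T$ from the critical line is asymptotic to $1/\psi$.
\end{cor}

\begin{rem}
Some lower bound on $x \log T$ is necessary in Theorem \ref{thm:count}, since a proportion cannot exceed $1$. When $x \log T$ stays bounded, terms with $n$ as large as a fixed power of $T$ carry a positive share of the variance, and Theorem \ref{thm:moments} controls only finitely many of their moments. This is what separates Theorem \ref{thm:limit} from a Gaussian law on the critical line for a given algebraic $\alpha$.
\end{rem}

\end{document}
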